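# Near-logarithmic hardness of covering points by lines, separating points by lines, and guarding simple polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the vertex cover number of any hypergraph with $n$ vertices and edges of size at most $K$ equals, up to a known scale and a factor $1+o(1)$, the number of lines needed to cover an efficiently sampled set of $n^{O(K)}$ points in the plane. From this and a deterministic variant we derive hardness results for three problems: covering points by lines, separating points by lines, and the point-guard art gallery problem in simple polygons. None has a constant-factor approximation unless P = NP. None has a $(\log N)^{1-\varepsilon}$-approximation unless NP has randomized quasi-polynomial algorithms. We also show that $1-1/e$ is the exact approximation threshold for covering as many points as possible with a given number of lines.

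## 1. Introduction

We study three problems. Inputs have rational coordinates, and $N$ is the number of input points or vertices.

- **Line Cover.** Given $P\subset\mathbb R^2$, find the least number $\operatorname{cov}(P)$ of lines whose union contains $P$.
- **Separation.** Given $P\subset\mathbb R^2$, find the least number $\operatorname{sep}(P)$ of lines such that any two points of $P$ lie strictly on opposite sides of one of them.
- **Art Gallery.** Given a simple polygon, without holes, find the least number of points in it that together see all of it.

### Previous results

Line Cover is NP-hard (Megiddo and Tamir [MT]) and APX-hard (Kumar, Arya and Ramesh [KAR]; Brodén, Hammar and Nilsson [BHN]). The best known approximation ratio is logarithmic. Dumitrescu and Jiang [DJ] showed that the greedy ratio is $\Theta(\log N)$, and that maximum coverage by lines is APX-hard. Logarithmic hardness is known for abstract set systems in which two sets share at most one element [KAR], but those systems do not come from the plane.

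Separation is NP-hard (Freimer, Mitchell and Piatko [FMP]). Har-Peled and Jones [HJ] gave a fast $O(\log \mathrm{OPT})$-approximation. The variant with axis-parallel lines has a 2-approximation [CDKW].

Art Gallery is APX-hard, and logarithmic hardness is known when holes are allowed (Eidenbenz, Stamm and Widmayer [ESW]). Bonnet and Miltzow [BM] gave an $O(\log\mathrm{OPT})$-approximation under integrality and general-position assumptions.

To our knowledge, a constant-factor approximation had not been ruled out for any of the three problems. Recently, Elbassioni, Gajjala and Ray [EGR] used the Unique Games theorem to rule one out for hitting boxes in $\mathbb R^3$, and halfspaces in $\mathbb R^6$, by points from a supplied list. Our problems are planar and have no such list: any line or guard position may be used.

### New results

**Theorem 1.** *The following hold for each of Line Cover, Separation (even with no three points collinear), and Art Gallery.*

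(a) *Approximation within any constant factor is NP-hard.*

(b) *For every fixed $\varepsilon\in(0,1)$, there is no polynomial-time $(\log N)^{1-\varepsilon}$-approximation unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\operatorname{polylog} n})$.*

(c) *For some $c>0$, there is no polynomial-time approximation with asymptotic ratio $c\log N/(\log\log N)^3$, unless the randomized Exponential Time Hypothesis fails.*

So the ratios of the greedy algorithm for Line Cover and of the Har-Peled–Jones algorithm are essentially the best possible.

**Theorem 2.** *Fix $\beta\ge1$ and $\varepsilon>0$. Given $P\subset\mathbb Z^2$ and an integer $m$, it is NP-hard to distinguish between the following cases:*

- *$m$ lines cover $P$;*
- *any set of at most $\beta m$ lines covers at most $(1-e^{-\beta}+\varepsilon)|P|$ points of $P$.*

*In particular, the greedy ratio $1-1/e$ for maximum coverage by lines is optimal unless $\mathrm P=\mathrm{NP}$.*

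The main structural result says that points and lines can simulate any covering problem. All our hypergraphs have at least one edge and no empty edge. Write $\tau(\mathcal H)$ for the least size of a *vertex cover*, that is, a vertex set meeting every edge.

**Theorem 3.** *Given a hypergraph $\mathcal H$ with $n$ vertices and edges of size at most $K$, a randomized algorithm running in time $n^{O(K)}$ outputs a set $P\subset\mathbb Z^2$ and a number $a=a(n,K)>0$ such that, with probability $1-O(n^{-1/2})$,*
$$\operatorname{cov}(P)=(1\pm n^{-1/2})\,a\,\tau(\mathcal H).$$
*The implied constants are absolute.*

Section 6 gives a further consequence for weak $\varepsilon$-nets.

### Method

We label a sparse random set of grid lines by vertices of $\mathcal H$, and keep a grid point when the labels through it contain an edge. A vertex cover then gives a cover by lines. The difficulty is the converse, since an optimal cover may depend on all the labels and may use any lines at all.

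To handle this, we reveal the behaviour of a small random fraction of the lines. Because two lines meet only once, this makes the lines through a typical point nearly independent. A vertex cover can then be read off from the conditional probabilities.

Random subsets of grids were used for $\varepsilon$-net lower bounds in [BS, HS]. The conditioning step is a form of the pinning, or correlation rounding, lemma of Montanari [Mo] and Raghavendra and Tan [RT].

The proof of Theorem 3 is self-contained. The hardness results use the standard hardness of Label Cover. Theorems 1(a) and 2 also use the sparse counting lemma of Conlon, Fox and Zhao [CFZ].

## 2. Proof of Theorem 3

Entropy $H$ and mutual information $I$ use natural logarithms.

**Lemma 4.** *If $Z$ is $\{0,1\}$-valued and $X,Y$ take finitely many values, then*
$$\mathbb E\,\big|\mathbb E[Z\mid X,Y]-\mathbb E[Z\mid X]\big|\le 2\sqrt{\mathbb EZ\cdot I(Z;Y\mid X)}.$$

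*Proof.* Put $\alpha=\mathbb E[Z\mid X]$ and $\beta=\mathbb E[Z\mid X,Y]$. Then $I(Z;Y\mid X)$ is the expectation of the binary relative entropy
$$d(\beta\|\alpha)=\int_\alpha^\beta\frac{\beta-t}{t(1-t)}\,dt\ge\frac{(\beta-\alpha)^2}{2(\alpha+\beta)},$$
where $0/0=0$. Apply Cauchy–Schwarz, using $\mathbb E[2(\alpha+\beta)]=4\,\mathbb EZ$. ∎

### 2.1 The construction

Let $V$ be the vertex set and $\tau=\tau(\mathcal H)$. We may assume that $K\le n$ and that $n$ is large. Set
$$L=n^2,\qquad p=q=n^{-7},\qquad \theta=p/n,\qquad R=n^{34K},\qquad M=n^3R,$$
and let $G=[R]\times[M]$.

Let $\mathcal B$ be the set of *base lines*: the lines that meet $G$ and have slope in $[L]$. Each point $g\in G$ lies on a set $\mathcal B_g$ of exactly $L$ base lines. A base line contains at most $R$ points of $G$, and an arbitrary line contains at most $M$.

Each slope contributes between $M$ and $M+LR$ base lines. Hence $a:=p|\mathcal B|$ satisfies
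$$pLM\le a\le(1+1/n)\,pLM,\qquad pLM=R/n^2. \tag{1}$$

Independently give each base line $\ell$ a label $\chi(\ell)\in V\cup\{0\}$, where each $v\in V$ has probability $p$. Output
$$P=\{g\in G:\ \chi(\mathcal B_g)\text{ contains an edge of }\mathcal H\}.$$

Fix a minimum vertex cover, and let $Y$ be the number of base lines whose label belongs to it. These lines cover $P$, so
$$\operatorname{cov}(P)\le Y,\qquad \mathbb EY=a\tau,\qquad \operatorname{Var}Y\le a\tau.$$
We will prove that
$$\mathbb E\operatorname{cov}(P)\ge(1-O(1/n))\,a\tau. \tag{2}$$
The theorem then follows from Markov's inequality for $Y-\operatorname{cov}(P)\ge0$ and Chebyshev's inequality for $Y$.

### 2.2 Conditioning on a few lines

Let $\mathcal A$ consist of the base lines and all lines through two points of $G$. For each labelling $\chi$, fix a minimum cover $S=S(\chi)$ of $P$ with $S\subseteq\mathcal A$. This is possible because a line that covers only one point can be replaced by a base line.

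Define the indicator variables
$$Z_m=\mathbf 1[m\in S]\quad(m\in\mathcal A),\qquad Z_{m,v}=\mathbf 1[\chi(m)=v,\ m\notin S]\quad(m\in\mathcal B,\ v\in V).$$
We say that these are *attached to* $m$. Let $\mathcal Z$ be the family of all of them. Let $\xi_m$ be the tuple of indicators attached to $m$, and put $\xi_T=(\xi_m)_{m\in T}$ for $T\subseteq\mathcal A$.

We have $\mathbb E|S|\le an$, and the expected number of lines with a nonzero label is $an$. An indicator with mean $x$ has entropy at most $x\ln(e/x)\le x\ln(e|\mathcal Z|)+1/|\mathcal Z|$. Since $\ln|\mathcal Z|=O(n\log n)$, it follows that
$$\sum_{Z\in\mathcal Z}\mathbb EZ\le 2an,\qquad \sum_{Z\in\mathcal Z}H(Z)\le an^3. \tag{3}$$

The function $\Phi(T)=\sum_Z H(Z\mid\xi_T)$ is decreasing in $T$ and takes values in $[0,an^3]$. Let $F_s$ contain each line of $\mathcal A$ with probability $s$, independently of the other lines and of $\chi$. Then
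$$-\frac{d}{ds}\mathbb E\,\Phi(F_s)=\sum_{\ell\in\mathcal A}\mathbb E\big[\Phi(F_s\setminus\{\ell\})-\Phi(F_s\cup\{\ell\})\big]\ge\sum_{\ell\in\mathcal A}\mathbb E\big[\Phi(F_s)-\Phi(F_s\cup\{\ell\})\big].$$
By the mean value theorem, the left side is at most $an^3/q$ for some $s\in[q,2q]$. Fix this $s$, and write $F=F_s$ and $\mathcal F=(F,\xi_F)$. We obtain
$$\sum_{Z\in\mathcal Z}\sum_{\ell\in\mathcal A}I(Z;\xi_\ell\mid\mathcal F)\le an^3/q. \tag{4}$$
Since $F$ is independent of $\chi$, (3) also gives
$$I(\chi;\mathcal F)\le H(\xi_F\mid F)\le 2qan^3. \tag{5}$$

Next we pass from single lines to small sets of lines. For $J=\{\ell_1,\dots,\ell_r\}$ with $r\le K$, we claim that
$$I(Z;\xi_J\mid\mathcal F)\le q^{-K}\sum_{\ell\in J}I(Z;\xi_\ell\mid\mathcal F). \tag{6}$$
To see this, put $\psi_i(T)=I(Z;\xi_{\ell_i}\mid\xi_T)\ge0$ and $J_i=\{\ell_1,\dots,\ell_{i-1}\}$. By the chain rule, the left side of (6) equals $\sum_i\mathbb E\,\psi_i(F\cup J_i)$. The law of $F\cup J_i$ is the law of $F$ conditioned on $F\supseteq J_i$, and this event has probability at least $q^K$. Hence $\mathbb E\,\psi_i(F\cup J_i)\le q^{-K}\,\mathbb E\,\psi_i(F)$, which proves (6).

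### 2.3 Most grid points are good

For $g\in G$, let $\mathcal T_g$ be the set of pairs $(Z,J)$ such that $Z$ is attached to a line $m\in\mathcal A$ through $g$, $J\subseteq\mathcal B_g\setminus\{m\}$, and $1\le|J|\le K$. For given $g$ and $Z$, there are at most $L^K$ choices of $J$. Define two functions of $\mathcal F$:
$$\operatorname{err}(g)=\sum_{(Z,J)\in\mathcal T_g}\mathbb E\Big[\,\big|\mathbb E[Z\mid\mathcal F,\xi_J]-\mathbb E[Z\mid\mathcal F]\big|\ \Big|\ \mathcal F\Big],$$
$$\operatorname{load}(g)=\sum_{m\in\mathcal A:\ g\in m}\Pr[m\in S\mid\mathcal F].$$

Consider all triples $(g,Z,J)$ with $(Z,J)\in\mathcal T_g$. A fixed $Z$ occurs in at most $ML^K$ of them. For fixed $Z$ and $\ell$, at most $L^K$ of them have $\ell\in J$, because **two distinct lines determine $g$**. Lemma 4, Cauchy–Schwarz, (3), (4) and (6) therefore give
$$\mathbb E\sum_{g\in G}\operatorname{err}(g)\le 2\sqrt{ML^K\cdot2an}\,\sqrt{L^Kq^{-K}\cdot an^3/q}\le 6n^{9K}R\sqrt M\le\frac{6\theta^K}{n}|G|.$$
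Here we used $a\le2R/n^2$ and $\sqrt M\ge n^{17K+1}$. We also have
$$\mathbb E\sum_{g\in G}\operatorname{load}(g)\le M\,\mathbb E|S|\le Man\le\frac2n|G|.$$

Call $g$ *good* if $\operatorname{err}(g)<\theta^K/3$ and $\operatorname{load}(g)\le1/2$. By Markov's inequality, the expected number of good points is $(1-O(1/n))|G|$.

### 2.4 Each good point yields a vertex cover

Call a pair $(\ell,v)\in\mathcal B\times V$ *blocked* if $\mathbb E[Z_{\ell,v}\mid\mathcal F]<\theta$.

**Lemma 5.** *If $g$ is good, then*
$$C(g)=\{v\in V:\ (\ell,v)\text{ is blocked for more than }L-K\text{ lines }\ell\in\mathcal B_g\}$$
*is a vertex cover of $\mathcal H$.*

*Proof.* Fix the outcome of $\mathcal F$. All probabilities in this proof are conditional on it.

Suppose that an edge $\{v_1,\dots,v_r\}$ misses $C(g)$. Each $v_i$ is unblocked on at least $K\ge r$ lines of $\mathcal B_g$. So we can choose distinct $\ell_1,\dots,\ell_r\in\mathcal B_g$ such that no $(\ell_i,v_i)$ is blocked.

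Let $\mathcal E_i$ be the event that $Z_{\ell_j,v_j}=1$ for all $j\le i$. It is determined by $\xi_{\ell_1},\dots,\xi_{\ell_i}$. For $i\ge2$, the quantity
$$\big|\Pr[\mathcal E_i]-\Pr[\mathcal E_{i-1}]\Pr[Z_{\ell_i,v_i}=1]\big|$$
is therefore at most the term of $\operatorname{err}(g)$ indexed by $(Z_{\ell_i,v_i},\{\ell_1,\dots,\ell_{i-1}\})$. Telescoping gives
$$\Pr[\mathcal E_r]\ge\theta^K-\operatorname{err}(g).$$

Put $J=\{\ell_1,\dots,\ell_r\}$. On $\mathcal E_r$, the point $g$ belongs to $P$ and no line of $J$ belongs to $S$. Some other line through $g$ must then belong to $S$. Using the terms of $\operatorname{err}(g)$ indexed by $(Z_m,J)$, we get
$$\Pr[\mathcal E_r]\le\sum_{m\ni g,\ m\notin J}\Pr[\mathcal E_r\text{ and }m\in S]\le\operatorname{load}(g)\Pr[\mathcal E_r]+\operatorname{err}(g).$$
Thus $\Pr[\mathcal E_r]\le2\operatorname{err}(g)$. The two bounds give $\theta^K\le3\operatorname{err}(g)$, a contradiction. ∎

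### 2.5 The cover pays for the blocked pairs

Let $b$ be the number of blocked pairs. By Lemma 5, for each good point $g$ there are at least $(L-K)\tau$ blocked pairs $(\ell,v)$ with $g\in\ell$. A base line contains at most $R$ grid points, and $K/L\le 1/n$. Hence, by (1),
$$p\,\mathbb Eb\ge(1-O(1/n))\,\frac{p\,|G|\,L\tau}{R}\ge(1-O(1/n))\,a\tau. \tag{7}$$

Put $\lambda_{\ell,v}=\Pr[\chi(\ell)=v\mid\mathcal F]$. The labels are independent, so for each $v$ we have $\sum_\ell I(\mathbf 1[\chi(\ell)=v];\mathcal F)\le I(\chi;\mathcal F)$. By Lemma 4, Cauchy–Schwarz and (5),
$$\sum_{v\in V}\sum_{\ell\in\mathcal B}\mathbb E|\lambda_{\ell,v}-p|\le2n\sqrt{a\cdot2qan^3}\le3a/n. \tag{8}$$

For a blocked pair,
$$\Pr[\chi(\ell)=v,\ \ell\in S\mid\mathcal F]\ge\lambda_{\ell,v}-\theta\ge(1-1/n)p-|\lambda_{\ell,v}-p|.$$
Sum this over the blocked pairs and take expectations. By (7) and (8),
$$\mathbb E|S|\ge(1-1/n)\,p\,\mathbb Eb-3a/n\ge(1-O(1/n))\,a\tau.$$
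This is (2), and Theorem 3 follows. ∎

## 3. A deterministic reduction for bounded edge size

**Theorem 6.** *Fix $K$ and $\varepsilon>0$. Given a hypergraph $\mathcal H$ on $V$ with edges of size at most $K$, possibly repeated, a deterministic polynomial-time algorithm outputs a nonempty set $P\subset\mathbb Z^2$ and a positive integer $a$ with the following properties.*

(i) *$\operatorname{cov}(P)\le a\,\tau(\mathcal H)$.*

(ii) *For every set $S$ of at most $a|V|$ lines, there is a random set $C\subseteq V$ with $\mathbb E|C|\le(1+\varepsilon)|S|/a$ such that*
$$\text{fraction of }P\text{ missed by }S\ \ge\ \mathbb E[\text{fraction of edges missed by }C]-\varepsilon.$$

### 3.1 Two tools

**Generic choices.** Suppose we are given $m$ nonzero rational polynomials of degree at most 2, and $2m+1$ allowed rational values for each variable. In polynomial time we can find an allowed assignment at which none of the polynomials vanishes. Fix the variables one at a time. At each step, each polynomial becomes identically zero for at most two values.

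**Sparse counting.** Let $\nu_1,\dots,\nu_L:[R]^L\to[0,\infty)$, where $\nu_t$ does not depend on coordinate $t$. For $z^0,z^1\in[R]^L$ and $\omega\in\{0,1\}^{[L]\setminus\{t\}}$, write $\nu_t(z^\omega)$ for the value of $\nu_t$ at $(z_i^{\omega_i})_{i\ne t}$. Call $(\nu_t)$ *$\delta$-pseudorandom* if, for every set $\mathcal I$ of pairs $(t,\omega)$,
$$\Big|\,\mathbb E_{z^0,z^1}\prod_{(t,\omega)\in\mathcal I}\nu_t(z^\omega)-1\Big|\le\delta. \tag{9}$$

**Theorem 7** (Conlon, Fox and Zhao). *For all $L\ge3$ and $\gamma>0$ there is $\delta>0$ such that the following holds for all $R$. To each $t$, and each nonnegative function $f_t$ on $[R]^L$ that does not depend on coordinate $t$, one can assign a function $\tilde f_t:[R]^L\to[0,1]$ with this property: whenever $0\le f_t\le\nu_t$ for all $t$ and $(\nu_t)$ is $\delta$-pseudorandom,*
$$|\mathbb Ef_t-\mathbb E\tilde f_t|\le\gamma\ \text{ for all }t,\qquad\Big|\mathbb E\prod_tf_t-\mathbb E\prod_t\tilde f_t\Big|\le\gamma.$$

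This combines Lemma 2.15 and Theorems 2.16 and 2.17 of [CFZ], for the complete $(L-1)$-uniform hypergraph on $[L]$. Take $\tilde f_t$ to be a $[0,1]$-valued function of least discrepancy from $f_t$, in the sense of their Definition 2.13. Their statements are asymptotic. They imply the form above, since a sequence of counterexamples with $\delta\to0$ would satisfy their linear forms condition.

### 3.2 Proof of Theorem 6

It suffices to prove the theorem for small $\varepsilon$, with errors $O(\varepsilon)$ whose implied constants are absolute.

First add new private vertices to each edge, so that all edges become distinct and of equal size. A private vertex in a set $C$ can always be replaced by an original vertex of its edge. So, after renaming $K$, we may assume that $\mathcal H$ is $K$-uniform with no repeated edges. Let $n=|V|$.

Put $L=\lceil K^2/\varepsilon\rceil$ and $\gamma=\varepsilon/L$, and take $\delta\le\gamma$ from Theorem 7. Let $p$ be a power of $1/2$ with $\varepsilon/(2nL)<p\le\varepsilon/(nL)$. Put $p_v=p$ for $v\in V$ and $p_0=1-np$. The integer $R$ will be a sufficiently large polynomial in $n$.

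**Labels.** For $z\in[R]^L$, let $\ell_t(z)$ be the *axis line* obtained by varying coordinate $t$ of $z$. Given a labelling $\chi$ of the axis lines by $V\cup\{0\}$, define
$$\nu_{t,v}(z)=\mathbf 1[\chi(\ell_t(z))=v]/p_v.$$
We need a labelling for which $(\nu_{t,v_t})_{t\in[L]}$ is $\delta$-pseudorandom for every $(v_t)\in(V\cup\{0\})^L$.

Let $r=L2^L$, and draw the labels $r$-wise independently with probabilities $p_v$. The usual construction, by polynomials of degree less than $r$ over a field of characteristic 2, has a sample space of polynomial size.

Let $X$ be one of the $O(n^L)$ averages appearing in (9). Both $X$ and $X^2$ are averages of products of at most $r$ factors, each factor at most $1/p$. In all but an $O(1/R)$ fraction of these products, the factors refer to distinct axis lines, and then the product has expectation 1. Thus $\mathbb E(X-1)^2=O(p^{-r}/R)$, with a constant depending on $L$.

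For a large enough polynomial $R$, Chebyshev's inequality and a union bound show that some labelling in the sample space satisfies all the conditions. Each condition can be checked in polynomial time, so we find such a labelling by enumeration.

**Drawing the grid in the plane.** Map $z$ to
$$\varphi(z)=\sum_{t=1}^L\alpha_{t,z_t}\cdot(1,t).$$
Each axis line is mapped into a line. We choose the integers $\alpha_{t,i}$ so that three distinct points that are not on a common axis line have non-collinear images.

For such points $z,z',z''$, put $A_t=\alpha_{t,z'_t}-\alpha_{t,z_t}$ and $B_t=\alpha_{t,z''_t}-\alpha_{t,z_t}$. The collinearity determinant is
$$\sum_{t<u}(u-t)(A_tB_u-A_uB_t).$$
As the $\alpha$'s vary, the vectors $(A_t,B_t)$ range independently over subspaces of $\mathbb R^2$. Each subspace is zero, the whole plane, or one of the three lines $A=0$, $B=0$, $A=B$. At least two of the subspaces are nonzero, because the points are not on an axis line. They do not all lie in the same one of the three lines, because the points are distinct.

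So two of the vectors can be made linearly independent while the others are zero. The determinant is therefore a nonzero polynomial, and a generic choice works for all triples at once.

Consequently $\varphi$ is injective, and distinct axis lines give distinct lines in the plane. Every other line contains at most two image points. We identify the grid with its image.

**The point set.** A *pattern* is a vector $\mathbf v\in(V\cup\{0\})^L$ that has exactly $K$ nonzero entries, these entries forming an edge. Let $P$ be the set of all $z$ for which $(\chi(\ell_t(z)))_t$ is a pattern. Put
$$b=R^Lp^Kp_0^{L-K}\cdot\#\{\text{patterns}\},\qquad a_0=pLR^{L-1},\qquad a=\lfloor(1+\delta)a_0\rfloor.$$
With $\mathbf v$ a uniformly random pattern, (9) gives
$$|P|=b\,\mathbb E_{\mathbf v,z}\prod_t\nu_{t,v_t}(z)=(1\pm\delta)b.$$
It also shows that each $v\in V$ labels at most $a$ lines. This proves (i).

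**Decoding a set of lines.** Let $|S|\le an\le2\varepsilon R^{L-1}$. The non-axis lines of $S$ cover at most $2|S|$ points, which is at most $\varepsilon b$ for large $R$.

Put $f_{t,v}(z)=\nu_{t,v}(z)\,\mathbf 1[\ell_t(z)\notin S]$. The axis lines of $S$ miss exactly
$$b\,\mathbb E_{\mathbf v,z}\prod_tf_{t,v_t}(z)$$
points of $P$.

Let $S_{t,v}$ be the set of axis lines in $S$ with direction $t$ and label $v$, and put
$$\beta_{t,v}=\mathbb E(\nu_{t,v}-f_{t,v})=\frac{|S_{t,v}|}{p_vR^{L-1}}.$$
By Theorem 7, $\mathbb E(1-\tilde f_{t,v})\le\beta_{t,v}+2\gamma$. Multiplying $1-\tilde f_{t,v}$ by a suitable constant in $[0,1]$ gives a function $h_{t,v}:[R]^L\to[0,1]$ with
$$\mathbb Eh_{t,v}\le\beta_{t,v},\qquad\mathbb E|1-h_{t,v}-\tilde f_{t,v}|\le2\gamma.$$
Moreover, $\sum_t\beta_{t,0}\le4\varepsilon$. Applying Theorem 7 to each pattern, we get
$$\mathbb E_{\mathbf v,z}\prod_tf_{t,v_t}(z)\ge\mathbb E_{\mathbf v,z}\prod_{t:\,v_t\ne0}\big(1-h_{t,v_t}(z)\big)-(2L+1)\gamma-4\varepsilon. \tag{10}$$

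Now choose $z\in[R]^L$ uniformly. Independently for each $v\in V$, choose a uniform $t(v)\in[L]$ and put $v$ into $C$ with probability $h_{t(v),v}(z)$. Then
$$\mathbb E|C|\le\frac1L\sum_{t}\sum_{v\in V}\beta_{t,v}\le\frac{|S|}{a_0}\le(1+\varepsilon)\frac{|S|}a.$$

For a uniformly random edge $e$, the map $t(\cdot)$ is injective on $e$ with probability at least $1-K^2/L\ge1-\varepsilon$. Conditioned on this, it describes a uniformly random pattern. So the expected fraction of edges missed by $C$ is at most $\varepsilon$ plus the expectation on the right of (10). This proves (ii) with error $O(\varepsilon)$. ∎

## 4. From covering to separating and guarding

Let $P\subset\mathbb Z^2$ have $N\ge1$ points. After an integer shear and a translation, we may assume that $P\subseteq[B]^2$ and that its points have distinct first coordinates. Here $B$ has polynomial bit length.

Some minimum cover of $P$ then uses only lines with slope in $[-(B-1),B-1]$. Indeed, a line through two points of $P$ has such a slope, and a line that covers only one point can be made horizontal.

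**Lemma 8.** *Let $m=N+1$. In polynomial time one can construct a set $Q$ of $2Nm^2$ points, no three collinear, such that*
$$\tfrac12m^2\operatorname{cov}(P)\le\operatorname{sep}(Q)\le2m^2\operatorname{cov}(P).$$

*Proof.* For $0\le i,j<m$, take a copy $P+(iB,jB)+\eta_{ij}$ of $P$, where $\eta_{ij}\in[0,1/4]^2$. Let $P'$ be the union of the copies.

Choose the $\eta_{ij}$ generically, so that every collinear triple of $P'$ lies in a single copy. This is possible: in any other triple, some point is the only one from its copy, so the collinearity determinant is a nonzero polynomial. Now every line meets at most two copies, and so
$$\operatorname{cov}(P')\ge\tfrac12m^2\operatorname{cov}(P).$$

Choose a rational $\delta\in(0,1/8)$, of polynomial bit length, such that no line passes within distance $2\delta$ of three non-collinear points of $P'$. Replace each $g\in P'$ by two points $g^+$ and $g^-$, within distance $\delta/(2B)$ of $g+(0,\delta)$ and $g-(0,\delta)$ respectively. Choose these points generically, so that no three are collinear. They form $Q$.

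A line separating $g^+$ from $g^-$ passes within $2\delta$ of $g$. So the points $g$ whose pairs are separated by one given line are collinear. Hence $\operatorname{sep}(Q)\ge\operatorname{cov}(P')$, which gives the lower bound.

For the upper bound, cover each copy by $\operatorname{cov}(P)$ lines with slope at most $B-1$ in absolute value. Such a line through $g$ separates $g^+$ from $g^-$. Then add:

- the $mN$ vertical lines $x=iB+x_0+1/2$, for $0\le i<m$ and $(x_0,y_0)\in P$;
- the $m$ horizontal lines $y=jB+1/2$, for $0\le j<m$.

These $m^2$ lines separate $P'$ and stay at distance at least $1/4$ from it. They therefore separate any two points of $Q$ from different pairs. The total number of lines is at most $m^2(\operatorname{cov}(P)+1)$. ∎

The next lemma is the known *spike box* construction; see [BHN]. We include a proof for completeness.

**Lemma 9.** *In polynomial time one can construct a simple polygon with $3N+4$ vertices whose minimum number of guards is $\operatorname{cov}(P)$.*

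*Proof.* For $g=(g_1,g_2)\in P$, let $g^*$ be the dual line $y=g_1x-g_2$. The vertical distance from a point $(x,y)$ to $g^*$ equals the vertical distance from $g$ to the line $\{(X,Y):Y=xX-y\}$.

Start with the box $[-B,B]\times[-3B^2,3B^2]$. For each $g$, attach a triangle whose apex is the point of $g^*$ with $x=B+1$. Its base lies on the side $x=B$, is centred on $g^*$, and has half-length $\delta=1/(10B^2)$. For $x\ge B$, the dual lines are at vertical distance at least 1 from one another. So the triangles are disjoint and the union is a simple polygon.

A guard on $g^*$ inside the box sees the whole box. It also sees the triangle of $g$: a segment from the guard to a point of that triangle stays within vertical distance $\delta$ of $g^*$, and so passes through the base. Hence the points dual to a minimum cover with the slopes above, which lie in the box, guard the polygon.

Conversely, a guard that sees the apex of $g$ lies in the cone spanned by the triangle at its apex. It is therefore within vertical distance $(2B+1)\delta<1/(3B)$ of $g^*$. If one guard sees three apices, the three corresponding points of $P$ are at vertical distance less than $1/(3B)$ from one line. Their collinearity determinant is then an integer of absolute value less than 1, so they are collinear. Thus any set of guards gives a cover of $P$ by at most as many lines. ∎

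## 5. Proofs of Theorems 1 and 2

A *Label Cover* instance consists of a biregular bipartite graph on $U\cup W$, an alphabet $\Sigma$, and a map $\pi_{uw}:\Sigma\to\Sigma$ for each edge $uw$. Its *value* is the maximum, over $\lambda:U\cup W\to\Sigma$, of the fraction of edges with $\pi_{uw}(\lambda(u))=\lambda(w)$.

We use the following standard consequence of the PCP theorem [AS, ALMSS] and parallel repetition [Ra]; see [Fe, DGKR].

**Theorem 10.** *Given a 3CNF formula with $s\ge2$ clauses and a number $\eta\in(0,1/2)$, one can construct in time $s^{O(\log(1/\eta))}$ a Label Cover instance with $2\le|\Sigma|\le\eta^{-O(1)}$. Its value is 1 if the formula is satisfiable, and at most $\eta$ otherwise.*

We may assume that $|U|=|W|$. To arrange this, take $|W|$ copies of each vertex of $U$ and $|U|$ copies of each vertex of $W$, and join all copies of adjacent vertices. This preserves the value.

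### 5.1 Theorems 2 and 1(a)

We use a form of Feige's construction [Fe]. Let $k\ge\beta$ be a large constant integer, and take $\eta=k^{-7}$. The hypergraph has vertex set $U\times\Sigma$. For every $w\in W$, every sequence $u_1,\dots,u_k$ of neighbours of $w$, and every function $z:\Sigma\to[k]$, it has the edge
$$\{(u_i,x):\ i\in[k],\ z(\pi_{u_iw}(x))=i\}.$$
Edges have size at most $k|\Sigma|$, which is a constant.

If the value is 1, a satisfying labelling $\lambda$ gives the vertex cover $\{(u,\lambda(u)):u\in U\}$, of size $|U|$. In particular, an empty edge shows that the formula is unsatisfiable, and in that case we output a fixed no-instance.

Suppose that the value is at most $\eta$. Let $C\subseteq U\times\Sigma$, and put $C_u=\{x:(u,x)\in C\}$. Choose $w,u_1,\dots,u_k$ at random, and let $T=\sum_i|C_{u_i}|$. By biregularity, $\mathbb ET=k|C|/|U|$. If the sets $\pi_{u_iw}(C_{u_i})$ are pairwise disjoint, then $C$ misses the edge with probability at least $(1-1/k)^T$ over $z$.

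For fixed $i\ne j$, the probability that $T\le k^2$ and the $i$th and $j$th sets intersect is at most $k^4\eta$. To see this, label each $u$ by a random element of $C_u$. Label each $w$ by the projection of a random element of $C_{u'}$, for a random neighbour $u'$. Use arbitrary labels when these sets are empty. The expected fraction of satisfied edges is at least $k^{-4}$ times the probability in question.

Outcomes with $T>k^2$ contribute at most $e^{-k}$ to $\mathbb E(1-1/k)^T$. By Jensen's inequality, the fraction of edges missed by $C$ is therefore at least
$$\mathbb E(1-1/k)^T-e^{-k}-k^6\eta\ \ge\ (1-1/k)^{k|C|/|U|}-2/k. \tag{11}$$

Apply Theorem 6 with error $1/k$, and set $m=a|U|$. If the formula is satisfiable, then $m$ lines cover $P$.

If it is unsatisfiable, then $|\Sigma|\ge1/\eta\ge\beta$, because a random labelling satisfies a $1/|\Sigma|$ fraction of the edges in expectation. So Theorem 6(ii) applies to any set of at most $\beta m$ lines. By (11) and Jensen's inequality, such a set misses at least a fraction
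$$(1-1/k)^{(k+1)\beta}-3/k$$
of $P$. This tends to $e^{-\beta}$ as $k\to\infty$, which proves Theorem 2.

Taking $\varepsilon<e^{-\beta}$, with $\beta$ arbitrarily large, gives Theorem 1(a) for Line Cover. Lemmas 8 and 9 give it for the other two problems. ∎

### 5.2 Theorem 1(b) and (c)

Theorem 3 costs $n^{O(K)}$, so we need a gap that is nearly linear in $K$, with few vertices. We use a pairwise independent substitute for the biased long code used in [DGKR].

**Lemma 11.** *Given a 3CNF formula with $s\ge 2$ clauses and a power of two $k\ge2$, one can construct a hypergraph with $n\le s^{O(\log k)}$ vertices and edges of size at most $K=O(k\log k)$, in time $s^{O(K\log k)}$. It has $\tau\le n/k$ if the formula is satisfiable, and $\tau>n/8$ otherwise.*

*Proof.* Use Theorem 10 with $\eta=1/(200k^2)$. Embed $\Sigma$ in $\mathbb F_k^d$, where $k^d\le k|\Sigma|$, and let $\Omega$ be the set of affine functions $\mathbb F_k^d\to\mathbb F_k$. The sets
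$$\Omega_x=\{\omega\in\Omega:\omega(x)=0\}\qquad(x\in\Sigma)$$
have density $1/k$ and are pairwise independent. Put $r=\lceil2k\ln|\Sigma|\rceil$ and $K=2r$.

The vertex set is $(U\cup W)\times\Omega$. For each Label Cover edge $uw$, the hypergraph has as edges all sets $(\{u\}\times A)\cup(\{w\}\times B)$ with $|A|,|B|\le r$ such that
$$\text{for every }x\in\Sigma,\qquad A\cap\Omega_x\ne\emptyset\quad\text{or}\quad B\cap\Omega_{\pi_{uw}(x)}\ne\emptyset. \tag{12}$$
Edges exist, since the zero function lies in every $\Omega_x$. If $\lambda$ satisfies all the constraints, then $\bigcup_{y\in U\cup W}\{y\}\times\Omega_{\lambda(y)}$ is a vertex cover of size $n/k$.

Conversely, let $C$ be a vertex cover with $|C|\le n/8$. For $y\in U\cup W$, put $D_y=\{\omega:(y,\omega)\notin C\}$. Call $y$ *light* if $D_y$ has density $\mu_y\ge1/2$ in $\Omega$. At most $|U|/2$ elements of $U\cup W$ are not light, so at least half of the Label Cover edges have two light endpoints.

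For light $y$, define the list
$$\Lambda_y=\{x\in\Sigma:\ |D_y\cap\Omega_x|<|D_y|/(2k)\}.$$
Under the uniform measure on $\Omega$, the functions $\mathbf 1_{\Omega_x}-1/k$ are orthogonal and have squared norm at most $1/k$. For $x\in\Lambda_y$, the inner product of this function with $\mathbf 1_{D_y}$ is less than $-\mu_y/(2k)$. Bessel's inequality gives $|\Lambda_y|\,\mu_y^2/(4k)\le\mu_y$, so $|\Lambda_y|\le8k$.

Since $|\Sigma|(1-1/(2k))^r<1$, a random sample shows that some set of at most $r$ elements of $D_y$ meets every $\Omega_x$ with $x\notin\Lambda_y$.

Let $uw$ be an edge with light endpoints. If $\pi_{uw}(\Lambda_u)\cap\Lambda_w$ were empty, the two sets just found for $u$ and $w$ would satisfy (12). They would then form an edge missed by $C$, which is impossible.

So choosing labels at random from the lists satisfies each such edge with probability at least $1/(64k^2)$. The value is thus at least $1/(128k^2)>\eta$, and the formula is satisfiable. ∎

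Apply Theorem 3 to this hypergraph, followed by Lemma 8 or Lemma 9 where needed. With probability $1-o(1)$ as $k\to\infty$, we obtain instances of each of our three problems with a gap of $\Omega(k)$ between the satisfiable and unsatisfiable cases. The running time, and hence $N$, is at most
$$\exp\big(O(k\log^2k\,\log s)\big).$$

For (b), take $k=\Theta((\log s)^{2/\varepsilon})$. The running time is quasi-polynomial in $s$, and $\log N=O(k^{1+\varepsilon/2}\log^2k)$. Hence $(\log N)^{1-\varepsilon}=o(k)$, and an approximation with this ratio would decide satisfiability.

For (c), take $k=\Theta(s^{1/4})$. Then $\log N=O(k\log^3k)$, so $\log N/(\log\log N)^3=O(k)$. For small enough $c$, the stated approximation would decide 3SAT in randomized time $\exp(O(s^{1/4}\log^3s))$. A formula on $v$ variables has $s=O(v^3)$ distinct clauses, so this time is $2^{o(v)}$. ∎

## 6. Weak nets for lines, and an open question

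A *weak $\varepsilon$-net for lines*, for a finite set $X\subset\mathbb R^2$, is a set of arbitrary points that meets every line containing at least $\varepsilon|X|$ points of $X$. Alon [Al] proved a superlinear lower bound on its size. The best earlier bound we know is $\Omega(\varepsilon^{-1}(\log\log\varepsilon^{-1})^{1/10})$, due to Balogh and Solymosi [BS]. For nets that must be subsets of $X$, Hoshen and Samotij [HS] recently proved the optimal bound $\Omega(\varepsilon^{-1}\log\varepsilon^{-1})$.

**Corollary 12.** *For arbitrarily small $\varepsilon$, there is a finite set $X\subset\mathbb R^2$ for which every weak $\varepsilon$-net for lines, even one using points at infinity, has size*
$$\Omega\Big(\frac1\varepsilon\cdot\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\Big).$$

*Proof.* Apply the construction of Section 2 to the complete $K$-uniform hypergraph on $2K$ vertices, which has $\tau=K+1$. For large $K$, with positive probability, at most $4Ka$ lines have a nonzero label and $\operatorname{cov}(P)\ge Ka/2$.

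Let $X$ be the set of points dual to the lines with a nonzero label, and put $\varepsilon=1/(4a)$. Each line dual to a point of $P$ contains at least $K\ge\varepsilon|X|$ points of $X$. By projective duality, meeting all these lines takes at least $\operatorname{cov}(P)\ge K/(8\varepsilon)$ points. Finally, $\log(1/\varepsilon)=\Theta(K\log K)$. ∎

Our near-logarithmic hardness results use randomized superpolynomial reductions, and the strongest of them is a factor $(\log\log N)^3$ below $\log N$. We leave open whether the three problems are NP-hard to approximate within $c\log N$ for some $c>0$.
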